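\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[width=6.5in,height=9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\wi}{\widetilde}
\newcommand{\cO}{\mathscr O}
\newcommand{\cJ}{\mathscr J}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cS}{\mathscr S}
\newcommand{\cK}{\mathscr K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
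\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\BigC}{Big}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Sharp asymptotics for sections vanishing along subvarieties]
{Sharp dimension asymptotics for spaces of holomorphic sections vanishing along subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a holomorphic line bundle on a compact normal complex space $X$ of dimension $n$. Consider the space $H^0_0(X,L^p)$ of sections of $L^p$ with vanishing order at least $\tau_jp$ along given subvarieties $\Sigma_j$, and the space $H^0_0(X|Y,L^p)$ of their restrictions to a subvariety $Y$ of dimension $m$. Coman, Marinescu and Nguy\^en proved that $\dim H^0_0(X|Y,L^p)\geq Cp^m$ when the data are big, $X$ is K\"ahler and $Y$ is not contained in a certain exceptional set. We prove, with no K\"ahler hypothesis, that this dimension equals $cp^m+O(p^{m-1})$, where $m!\,c>0$ is a restricted volume. For $Y=X$ we also determine the term of order $p^{n-1}$, with remainder $O(p^{n-2})$. Both remainders are optimal. In particular, every big line bundle $L$ on a projective manifold $M$ satisfies
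\[h^0(M,L^p)=\frac{\vol(L)}{n!}\,p^n-\frac{\langle L^{n-1}\rangle\cdot K_M}{2(n-1)!}\,p^{n-1}+O(p^{n-2}).\]
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:Intro}

Let $L$ be a holomorphic line bundle on a projective manifold $X$ of dimension $n$, and write $L^p=L^{\otimes p}$. For ample $L$ the dimension of $H^0(X,L^p)$ is eventually a polynomial in $p$, computed by the Riemann-Roch theorem. For big $L$ one has $\dim H^0(X,L^p)=\vol(L)p^n/n!+o(p^n)$, where the volume $\vol(L)$ is positive and possibly irrational (see \cite[Sections 2.2 and 11.4]{La04}). The restrictions of these sections to a subvariety $Y$ of dimension $m$ are counted in the same way, up to $o(p^m)$, by the restricted volume, provided that $Y$ does not lie in the augmented base locus of $L$ \cite{ELMNP09,H12}.

Coman, Marinescu and Nguy\^en \cite{CMN19,CMN23} considered such questions on singular spaces, for sections with prescribed vanishing. The purpose of this paper is to find the dimensions of their spaces with optimal remainders. We keep their hypotheses:

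\smallskip
(A) $X$ is a reduced, irreducible, normal compact complex space of dimension $n$, with singular locus $X_\sing$.

\smallskip
(B) $L\to X$ is a holomorphic line bundle.

\smallskip
(C) $\Sigma=(\Sigma_1,\ldots,\Sigma_\ell)$, where the $\Sigma_j\subsetneq X$ are distinct irreducible analytic sets, none of them contained in $X_\sing$. Their union is denoted by $\Sigma^\cup$.

\smallskip
(D) $\tau=(\tau_1,\ldots,\tau_\ell)\in(0,\infty)^\ell$, and $\tau_j>\tau_k$ whenever $\Sigma_j\subsetneq\Sigma_k$.

\smallskip
(E) $Y\subset X$ is an irreducible analytic set of dimension $m\geq1$, not contained in $X_\sing\cup\Sigma^\cup\cup A$. Here $A=A(L,\Sigma,\tau)$ is the analytic set recalled in \eqref{e:A}. We allow $Y=X$.

\smallskip
With $t_{j,p}=\lceil\tau_jp\rceil$, the spaces in question are
\begin{align*}
H^0_0(X,L^p)&=\{S\in H^0(X,L^p):\ \ord(S,\Sigma_j)\geq t_{j,p}\text{ for all }j\},\\
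H^0_0(X|Y,L^p)&=\{S|_Y:\ S\in H^0_0(X,L^p)\}.
\end{align*}
One sets $\Vol_{Y,\Sigma,\tau}(L)=\limsup_{p\to\infty} m!\,p^{-m}\dim H^0_0(X|Y,L^p)$.

\begin{Definition}[\cite{CMN19}]
The triplet $(L,\Sigma,\tau)$ is \emph{big} when $\Vol_{X,\Sigma,\tau}(L)>0$.
\end{Definition}

The first main theorem of \cite{CMN23} (Theorem 1.2 there) states that if $(L,\Sigma,\tau)$ is big, $X$ is K\"ahler and $Y$ satisfies (E), then $\dim H^0_0(X|Y,L^p)\geq Cp^m$ for some $C>0$ and all large $p$. We strengthen it as follows.

\begin{Theorem}\label{T:restr}
Assume (A)--(E) and that $(L,\Sigma,\tau)$ is big. Then $\Vol_{Y,\Sigma,\tau}(L)>0$ and
\begin{equation}\label{e:restr}
\dim H^0_0(X|Y,L^p)=\frac{\Vol_{Y,\Sigma,\tau}(L)}{m!}\,p^m+O(p^{m-1})\quad\text{as }p\to\infty.
\end{equation}
\end{Theorem}

The proof is in Section \ref{S:Dim}, where the leading coefficient is identified with the restricted volume of a real class on a projective modification of $X$. For line bundles on projective manifolds, the existence and positivity of the limit are due to Ein, Lazarsfeld, Musta\c t\u a, Nakamaye and Popa \cite{ELMNP09}; see \cite{LM09,KK12} for graded linear series and \cite{BCL14} for normal varieties. Monge-Amp\`ere formulas for the limit were obtained by Hisamoto \cite{H12} and Matsumura \cite{Ma13}, by Darvas and Xia \cite{DX24} for singular metrics, and by Finski \cite{Fi26} for arbitrary graded linear series. These results determine the dimension up to $o(p^m)$. The main point of Theorem \ref{T:restr} is the remainder, which to our knowledge is new even for projective manifolds and without vanishing conditions.

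When $Y\neq X$ there is in general no coefficient of $p^{m-1}$ in \eqref{e:restr}, even for integral $\tau$ (Example \ref{E:F2}). The condition $Y\not\subset A$ is not needed for \eqref{e:restr} when $Y$ is a hypersurface (Remark \ref{R:hyp}), but it cannot be dropped in codimension two (Example \ref{E:tors}).

\medskip

For $Y=X$ the next term can be computed. A \emph{projective model} of $(X,\Sigma)$, defined in Section \ref{SS:model}, is a modification $\rho:M\to X$, with $M$ a projective manifold, on which the vanishing conditions are expressed by effective divisors $S_1,\ldots,S_\ell$. Put
\begin{equation}\label{e:xi}
\xi=c_1(\rho^\star L)-\sum_{j=1}^\ell\tau_jS_j\in N^1(M)_\R.
\end{equation}
We write $K_M$ for the canonical class of $M$ and $\langle\xi^{n-1}\rangle$ for the positive intersection product of Boucksom, Favre and Jonsson \cite{BFJ09}.

\begin{Theorem}\label{T:global}
Assume (A)--(D), $n\geq2$, and that $(L,\Sigma,\tau)$ is big. Then projective models exist. On each of them the class $\xi$ is big and, as $p\to\infty$,
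\[\dim H^0_0(X,L^p)=\frac{\vol(\xi)}{n!}\,p^n-\frac{p^{n-1}}{(n-1)!}\,\langle\xi^{n-1}\rangle\cdot\Big(\frac{K_M}2+\sum_{j=1}^\ell(t_{j,p}-\tau_jp)S_j\Big)+O(p^{n-2}).\]
\end{Theorem}

So the only oscillation at order $p^{n-1}$ is the one caused by rounding $\tau_jp$. The remainder is again optimal (Example \ref{E:F2}). We deduce Theorem \ref{T:global} from a two-term Riemann-Roch formula which holds locally uniformly on the big cone.

\begin{Theorem}\label{T:RR}
Let $M$ be a projective manifold of dimension $n\geq2$, $E$ a holomorphic vector bundle of rank $r$ on $M$, and $\cK\subset N^1(M)_\R$ a compact set of big classes. There exist $C,p_0>0$ such that
\[\Big|\dim H^0(M,D\otimes E)-\frac{r\vol(D)}{n!}-\frac{\langle D^{n-1}\rangle\cdot\big(c_1(E)-\frac r2K_M\big)}{(n-1)!}\Big|\leq Cp^{n-2}\]
for all real $p\geq p_0$ and all line bundles $D$ whose class lies in $p\cK$.
\end{Theorem}

Taking $E$ trivial and $D=L^p$ gives the formula in the abstract. Theorems \ref{T:global} and \ref{T:RR} are proved in Section \ref{S:second}. On surfaces, the expansion of $\dim H^0(M,L^p)$ goes back to Zariski \cite{Z62} and was made precise by Cutkosky and Srinivas \cite{CS93}. In higher dimension, Li \cite[Section 4]{Li21} called $\langle L^{n-1}\rangle\cdot K_M$ the first Riemann-Roch coefficient of $L$. He noted that it gives the second term when $L$ is big and nef, and expressed doubt about the general case because of an example in \cite{CS93}. Theorem \ref{T:RR} shows that it always gives the second term; see also Example \ref{E:CS}. Li's conjecture on computing this coefficient from Fujita approximations is the subject of recent work of Trusiani \cite{Tr26}, which we do not use.

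Our proofs draw on several known ideas. For Theorem \ref{T:restr} we count sections by their valuations along a flag, as in the theory of Okounkov bodies \cite{LM09,KK12}, and we use $L^2$ extension to show that a valuation can be rounded at the cost of a fixed twist. The use of multiplier ideals with a fixed twist goes back to \cite{DEL00}. For Theorem \ref{T:RR} we reduce to positive characteristic, where the Frobenius map compares $D$ with its high multiples and produces the term $K_M/2$. This step is modeled on the work of Huneke, McDermott and Monsky \cite{HMM04} and of Kurano \cite{Ku06} on the second coefficient of Hilbert-Kunz functions. The vanishing theorem used there is in the spirit of Arapura \cite{Ar04}.

\section{Preliminaries}\label{S:Prelim}

This section fixes notation and states the results that we quote.

\subsection{Divisorizations and non-K\"ahler loci}\label{SS:div}

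By \cite[Proposition 1.4]{CMN19}, the pair $(X,\Sigma)$ has a \emph{divisorization} $(\wi X,\pi,\wi\Sigma)$. We use the following properties. The space $\wi X$ is a compact manifold, and $\pi:\wi X\to X$ is a modification which is biholomorphic over the complement of $X_\sing\cup\Sigma^\cup$. The $\wi\Sigma_j$ are smooth connected hypersurfaces with $\pi(\wi\Sigma_j)=\Sigma_j$. By \cite[Corollary 3.4]{CMN19}, pulling back and dividing by the equations of the $\wi\Sigma_j$ gives an isomorphism
\begin{equation}\label{e:iso}
H^0_0(X,L^p)\cong H^0\Big(\wi X,\pi^\star L^p\otimes\cO\big(-\textstyle\sum_jt_{j,p}\wi\Sigma_j\big)\Big).
\end{equation}
If $(L,\Sigma,\tau)$ is big, then the $\partial\overline\partial$-class $\Theta_\pi=c_1(\pi^\star L)-\sum_j\tau_j\{\wi\Sigma_j\}$ is big, that is, it contains a K\"ahler current \cite[Theorem 1.6]{CMN19}.

The non-K\"ahler locus $E_{nK}(\Theta_\pi)$ is the analytic set of points at which all K\"ahler currents in $\Theta_\pi$ have positive Lelong number. By \cite{D92}, \cite[Theorem 3.17]{Bo04} and Hironaka's theorem (see also \cite[Section 2.1]{CMN23}), there are a K\"ahler current $T\in\Theta_\pi$ and a composition $\mu_1$ of blow-ups with smooth centers lying over $E_{nK}(\Theta_\pi)$ such that
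\begin{equation}\label{e:T}
\mu_1^\star T=\beta_1+[F_1].
\end{equation}
Here $\beta_1$ is a smooth closed form and $F_1$ is an effective $\R$-divisor lying over $E_{nK}(\Theta_\pi)$. The set in hypothesis (E) is
\begin{equation}\label{e:A}
A=\bigcap\pi\big(E_{nK}(\Theta_\pi)\big),
\end{equation}
where the intersection runs over all divisorizations.

\subsection{Volumes and restricted volumes}\label{SS:vol}

Let $M$ be a projective manifold of dimension $n$. We write line bundles on $M$ additively, use the same letter for a line bundle and its class in $N^1(M)_\R$, and set $h^0(D)=\dim H^0(M,D)$. For an irreducible subvariety $V$ of dimension $m\geq1$, let $h^0(M|V,D)$ be the rank of the restriction map $H^0(M,D)\to H^0(V,D|_V)$, and let
\[\vol_{M|V}(D)=\limsup_{k\to\infty}m!\,k^{-m}h^0(M|V,kD),\qquad \vol=\vol_{M|M}.\]
Let $\BigC^V(M)$ be the open convex cone of all sums of an ample class and an effective $\R$-divisor whose support does not contain $V$. These are the classes whose augmented base locus does not contain $V$. The big cone is $\BigC(M)=\BigC^M(M)$.

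\begin{Theorem}[{\cite[Theorem A]{ELMNP09}}]\label{T:ELMNP}
The restricted volume induces a continuous positive function on $\BigC^V(M)$. It is homogeneous of degree $m$, and its $m$-th root is concave.
\end{Theorem}

\begin{Theorem}[{\cite[Theorems A and B]{BFJ09}}]\label{T:BFJ}
The function $\vol$ is of class $\mathscr C^1$ on $\BigC(M)$, and its differential at $\zeta$ is $G\mapsto n\langle\zeta^{n-1}\rangle\cdot G$. If $V$ is a prime divisor and $\zeta\in\BigC^V(M)$, then $\langle\zeta^{n-1}\rangle\cdot V=\vol_{M|V}(\zeta)$.
\end{Theorem}

To remove factorials we write
\[v(\zeta)=\frac{\vol(\zeta)}{n!}\,,\qquad v'_\zeta(G)=\frac{\langle\zeta^{n-1}\rangle\cdot G}{(n-1)!}\,.\]

We say that an estimate $f(D)=O(p^j)$ holds \emph{on} an open cone if, for each compact subset $\cK$ of the cone, there are $C,p_0$ with $|f(D)|\leq Cp^j$ whenever $p\geq p_0$ and $D\in p\cK$. The constants may depend on data declared to be fixed. Such an estimate remains valid when $D$ is replaced by $D+G$ with $G$ fixed, as one sees by enlarging $\cK$ slightly.

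\begin{Lemma}\label{L:Lip}
The following hold uniformly for $G,G'$ in a bounded subset of $N^1(M)_\R$.

(i) On $\BigC^V(M)$ we have $\vol_{M|V}(\zeta+G)=\vol_{M|V}(\zeta)+O(p^{m-1})$.

(ii) If $n\geq2$, then on $\BigC(M)$ we have
\[v'_{\zeta+G}(G')=v'_\zeta(G')+O(p^{n-2}),\qquad v(\zeta+G)=v(\zeta)+v'_\zeta(G)+O(p^{n-2}).\]
\end{Lemma}

\begin{proof}
Concave functions on open convex sets are locally Lipschitz, so (i) follows from Theorem \ref{T:ELMNP} by homogeneity.

If $V$ is an ample prime divisor, then $\BigC^V(M)=\BigC(M)$, because any multiple of $V$ in the effective part of a decomposition can be moved to the ample part. Such divisors span $N^1(M)_\R$. The first estimate in (ii) therefore follows from (i) and Theorem \ref{T:BFJ}. The second follows by integration.
\end{proof}

Part (ii) is the local $\mathscr C^{1,1}$ regularity of the volume, for which see also \cite{CT25}.

\subsection{Multiplier ideals and $L^2$ extension}\label{SS:ext}

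For an effective $\Q$-divisor $\Delta$, let $\cJ(\Delta)$ be its multiplier ideal. It decreases as $\Delta$ increases, and $\cJ(\Delta+Z)=\cJ(\Delta)\otimes\cO(-Z)$ for an effective integral divisor $Z$. For a big line bundle $D$, the asymptotic multiplier ideal $\cJ(\|D\|)$ satisfies
\begin{align}
&H^0\big(M,\cO(D)\otimes\cJ(\|D\|)\big)=H^0(M,D),\label{e:base}\\
&H^i\big(M,\cO(K_M+D+P)\otimes\cJ(\|D\|)\big)=0\quad\text{for $i>0$ and $P$ ample};\label{e:Nadel}
\end{align}
see \cite[Proposition 11.2.10 and Theorem 11.2.12]{La04}.

We use Hisamoto's form of the Ohsawa-Takegoshi-Manivel theorem \cite[Theorem 1.4]{H12}, quoted also in \cite[Theorem 2.4]{CMN23}. Given a submanifold $W$ of a projective manifold $M$ and a K\"ahler form $\omega$, it provides a constant $N_0$ with the following property. For any line bundle with a singular metric of curvature $\geq N_0\omega$, each holomorphic $L^2$ section over $W$ extends to a holomorphic $L^2$ section over $M$.

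\begin{Lemma}\label{L:ext}
Let $W\subset M$ be a connected submanifold of positive dimension, or a point on a curve $M$. There is a line bundle $B$ on $M$ with the following property. Let $N$ be a line bundle and $\Delta$ an effective $\Q$-divisor such that $W\not\subset\Supp\Delta$ and $N-\Delta-B$ is ample. Then every section of $N|_W\otimes\cJ(\Delta|_W)$ extends to a section of $N\otimes\cJ(\Delta)$.
\end{Lemma}

\begin{proof}
In the first case choose $B$ with a smooth metric of curvature $\geq N_0\omega$. Then $N$ has a singular metric whose curvature is the sum of $[\Delta]$ and a smooth form $\geq N_0\omega$. Its multiplier ideals on $M$ and on $W$ are $\cJ(\Delta)$ and $\cJ(\Delta|_W)$, so Hisamoto's theorem applies.

If $M$ is a curve of genus $g$, take $\deg B=2g$. The line bundle $N\otimes\cJ(\Delta)=N-\lfloor\Delta\rfloor$ has degree $>2g$, hence it has no base points.
\end{proof}

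\section{Dimension of the restricted spaces}\label{S:Dim}

We first move the problem to a projective manifold. We then compare the number of restricted sections of an arbitrary line bundle with the corresponding number for its multiples.

\subsection{Projective models}\label{SS:model}

A \emph{projective model} of $(X,\Sigma)$ consists of a divisorization $(\wi X,\pi,\wi\Sigma)$ and a finite composition $\mu:M\to\wi X$ of blow-ups with smooth centers such that $M$ is projective. We set
\[\rho=\pi\circ\mu,\qquad S_j=\mu^\star\wi\Sigma_j,\qquad D_p=p\rho^\star L-\sum_{j=1}^\ell t_{j,p}S_j.\]
The class in \eqref{e:xi} is $\xi=\mu^\star\Theta_\pi$. It is big if $(L,\Sigma,\tau)$ is big, since pull-back by $\mu$ preserves bigness \cite[Lemma 3.6]{CMN23}. In $N^1(M)_\R$ we have
\begin{equation}\label{e:Dp}
D_p=p\xi-G_p,\qquad G_p=\sum_{j=1}^\ell(t_{j,p}-\tau_jp)S_j,
\end{equation}
and the sequence $G_p$ is bounded.

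By \eqref{e:iso}, $H^0_0(X,L^p)\cong H^0(M,D_p)$. Let $V\subset M$ be irreducible with $\rho(V)=Y\not\subset\Sigma^\cup$. Then $V$ lies in no $S_j$, so under this isomorphism the sections vanishing on $Y$ correspond to those vanishing on $V$. Hence
\begin{equation}\label{e:dim}
\dim H^0_0(X|Y,L^p)=h^0(M|V,D_p).
\end{equation}

The next lemma removes the K\"ahler hypothesis. Its proof follows that of \cite[Theorem 3.4]{DP04}.

\begin{Lemma}\label{L:model}
Assume (A)--(E) and that $(L,\Sigma,\tau)$ is big. There are a projective model and a connected $m$-dimensional submanifold $V\subset M$ such that $\rho(V)=Y$ and $\xi\in\BigC^V(M)$.
\end{Lemma}

\begin{proof}
By (E) we can choose a divisorization with $Y\not\subset\pi(E_{nK}(\Theta_\pi))$. Take $T$ and $\mu_1$ as in \eqref{e:T}. Then $\pi\circ\mu_1$ is biholomorphic over a general point of $Y$, and the strict transform of $Y$ is not contained in $\Supp F_1$.

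Apply embedded resolution \cite{BM97} to this strict transform. We obtain a composition $\mu:M\to\wi X$ of blow-ups with smooth centers such that the strict transform $V$ of $Y$ is smooth and is not contained in the exceptional locus of $\mu$. Moreover $\mu^\star T=\beta+[F]$, where $\beta$ is smooth and closed, $F\geq0$, and $V\not\subset\Supp F$.

Let $\omega$ be a Hermitian form on $\wi X$ with $T\geq\omega$. Then $\beta\geq\mu^\star\omega$ off $\Supp F$, and hence everywhere. By \cite[Lemma 2.2]{CMM17}, there are an effective $\mu$-exceptional $\R$-divisor $F'$ and a smooth closed form $\eta$ in its class such that $\mu^\star\omega-\eta>0$. Thus $\beta-\eta$ is a K\"ahler form. As $\rho^\star L$ is big, $M$ is also Moishezon, so it is projective. Finally,
\[\xi=\{\beta-\eta\}+\{F+F'\},\qquad V\not\subset\Supp(F+F').\]
The K\"ahler class $\{\beta-\eta\}$ belongs to $N^1(M)_\R$ by this identity, so it is ample.
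\end{proof}

\subsection{Comparison with multiples}\label{SS:comp}

No positivity is required of $D$ in the following statement.

\begin{Proposition}\label{P:comp}
Let $V$ be a connected submanifold of dimension $m\geq1$ of a projective manifold $M$, and let $H$ be very ample on $M$. There exists $a\in\N$ such that, for every line bundle $D$ on $M$ and every $k\geq1$,
\begin{align}
k^m\,h^0(M|V,D)&\leq h^0\big(M|V,k(D+mH)\big),\label{e:up}\\
h^0(M|V,kD)&\leq k^m\,h^0(M|V,D+aH).\label{e:low}
\end{align}
Consequently,
\begin{equation}\label{e:sand}
\vol_{M|V}(D-aH)\leq m!\,h^0(M|V,D)\leq\vol_{M|V}(D+mH).
\end{equation}
\end{Proposition}

\begin{proof}
Choose general sections $h_1,\ldots,h_m$ of $H$. Put $V_0=V$ and $V_i=V_{i-1}\cap\{h_i=0\}$ for $1\leq i<m$. These are connected manifolds, by Bertini's theorem. Let $V_m=\{y\}$, where $y$ is one of the zeros of $h_m$ on the curve $V_{m-1}$; these zeros are simple. Let $\sigma_i$ be the canonical section of $\cO_{V_{i-1}}(V_i)$, and fix $h_0\in H^0(M,H)$ with $h_0(y)\neq0$.

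For a nonzero section $s_0$ of a line bundle on $V$, define inductively
\[\nu_i=\ord(s_{i-1},V_i),\qquad s_i=(s_{i-1}/\sigma_i^{\nu_i})|_{V_i},\]
and set $\nu(s_0)=(\nu_1,\ldots,\nu_m)$. The map $\nu$ turns products into sums. On the nonzero elements of a space of sections of dimension $d$ it takes exactly $d$ values \cite[Section 1.1]{LM09}. So if $\Gamma(D)$ denotes the set of values $\nu(s|_V)$, for $s\in H^0(M,D)$ with $s|_V\neq0$, then
\[\#\Gamma(D)=h^0(M|V,D).\]
Note that $\nu(h_0|_V)=0$ and that $\nu(h_i|_V)$ is the $i$-th coordinate vector.

Let $s$ realize $\gamma\in\Gamma(D)$, and let $r\in\{0,\ldots,k-1\}^m$. The section
\[s^k\,h_1^{r_1}\cdots h_m^{r_m}\,h_0^{km-r_1-\cdots-r_m}\]
shows that $k\gamma+r\in\Gamma(k(D+mH))$. These vectors are pairwise distinct, which proves \eqref{e:up}.

For \eqref{e:low} we show that, for a suitable $a$,
\begin{equation}\label{e:round}
\gamma\in\Gamma(kD)\ \Longrightarrow\ \lceil\gamma/k\rceil\in\Gamma(D+aH),
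\end{equation}
where the rounding is coordinatewise. This suffices, because the map $\gamma\mapsto\lceil\gamma/k\rceil$ on $\Z^m$ is $k^m$-to-one.

Let $B$ and $B_i$ be the line bundles given by Lemma \ref{L:ext} for the pairs $V\subset M$ and $V_i\subset V_{i-1}$. Choose $a$ so large that $aH-B$ is ample on $M$, and that the classes
\begin{equation}\label{e:ample}
aH|_{V_{i-1}}-\sum_{j=1}^i\theta_j\,\cO_{V_{j-1}}(V_j)|_{V_{i-1}}-B_i
\end{equation}
are ample on $V_{i-1}$ for $1\leq i\leq m$ and all $\theta_j\in[0,1]$. This choice involves neither $D$ nor $k$.

Let $s\in H^0(M,kD)$ realize $\gamma$. Put $s_0=s|_V$, $\alpha=\gamma/k$ and $\beta=\lceil\alpha\rceil$. Consider the effective $\Q$-divisors
\[\Delta=\tfrac1k\dv(s)\ \text{ on }M,\qquad\Delta_i=\tfrac1k\dv(s_i)\ \text{ on }V_i,\qquad\Delta'_{i-1}=\Delta_{i-1}-\alpha_iV_i\ \text{ on }V_{i-1}.\]
Then $V_i\not\subset\Supp\Delta'_{i-1}$ and $\Delta'_{i-1}|_{V_i}=\Delta_i$. Define line bundles by
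\[N_0=(D+aH)|_V,\qquad N'_{i-1}=N_{i-1}-\beta_iV_i,\qquad N_i=N'_{i-1}|_{V_i}.\]
By induction on $i$, the class of $N'_{i-1}-\Delta'_{i-1}-B_i$ is \eqref{e:ample} with $\theta_j=\beta_j-\alpha_j$. It is therefore ample.

We now construct nonzero sections $u_i$ of $N_i\otimes\cJ(\Delta_i)$ on $V_i$ by descending induction. Start with any nonzero vector $u_m$ over the point $y$. Given $u_i$, Lemma \ref{L:ext} extends it to a section $u'_{i-1}$ of $N'_{i-1}\otimes\cJ(\Delta'_{i-1})$. Set $u_{i-1}=\sigma_i^{\beta_i}u'_{i-1}$. Since $\beta_i\geq\alpha_i$, this is a section of
\[N_{i-1}\otimes\cJ(\Delta'_{i-1}+\beta_iV_i)\subset N_{i-1}\otimes\cJ(\Delta_{i-1}).\]
By construction $\nu(u_0)=\beta$. Since $(D+aH)-\Delta-B\equiv aH-B$ is ample, one more application of Lemma \ref{L:ext} extends $u_0$ to a section of $D+aH$ on $M$. This proves \eqref{e:round}.

To get \eqref{e:sand}, divide by $k^m$ and let $k\to\infty$ in \eqref{e:up}, and in \eqref{e:low} applied to $D-aH$.
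\end{proof}

\subsection{Proof of Theorem \ref{T:restr}}

Let $V\subset M$ be as in Proposition \ref{P:comp}. By \eqref{e:sand} and Lemma \ref{L:Lip}(i),
\begin{equation}\label{e:unif}
h^0(M|V,D)=\frac{\vol_{M|V}(D)}{m!}+O(p^{m-1})\quad\text{on }\BigC^V(M).
\end{equation}
Now take $M$ and $V$ from Lemma \ref{L:model}. By \eqref{e:Dp}, $D_p/p\to\xi\in\BigC^V(M)$. Using \eqref{e:dim}, \eqref{e:unif} and Lemma \ref{L:Lip}(i), we obtain
\[m!\dim H^0_0(X|Y,L^p)=\vol_{M|V}(p\xi-G_p)+O(p^{m-1})=\vol_{M|V}(\xi)\,p^m+O(p^{m-1}).\]
Hence $\Vol_{Y,\Sigma,\tau}(L)=\vol_{M|V}(\xi)$, and this number is positive by Theorem \ref{T:ELMNP}. \qed

\section{The second coefficient}\label{S:second}

In this section $M$ is a projective manifold of dimension $n\geq2$, and $K=K_M$. All estimates in $p$ hold on $\BigC(M)$, in the sense of Section \ref{SS:vol}. We fix a very ample line bundle $H$ such that $H-K$ is ample, and write $\cS(k)=\cS\otimes\cO(kH)$ for a coherent sheaf $\cS$. For a big line bundle $D$, let
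\[\cF_D=\cO(D)\otimes\cJ(\|D\|).\]
The idea is to show that the top Chern character of a fixed twist of $\cF_D$ is close to $h^0(D)$, up to an explicit correction, and that it is also close to a volume.

\subsection{Twisting by a fixed bundle}

\begin{Lemma}\label{L:twist}
If $E$ is a fixed vector bundle of rank $r$, then
\[h^0(D\otimes E)=r\,h^0(D)+v'_D(c_1(E))+O(p^{n-2}).\]
\end{Lemma}

\begin{proof}
Suppose first that $E=\cO(V)$, with $V$ a smooth connected very ample divisor. Then $h^0(D+V)-h^0(D)=h^0(M|V,D+V)$, and $\BigC^V(M)=\BigC(M)$. The assertion follows from \eqref{e:unif}, Theorem \ref{T:BFJ} and Lemma \ref{L:Lip}.

Any line bundle has the form $V_1-V_2$ with two such divisors. We have
\[h^0(D+V_1-V_2)-h^0(D)=\big[h^0(D-V_2+V_1)-h^0(D-V_2)\big]-\big[h^0(D)-h^0(D-V_2)\big].\]
So the case $r=1$ follows from the previous one and Lemma \ref{L:Lip}(ii).

In general, filter $E$ by coherent subsheaves with torsion-free quotients of rank one. The double duals of the quotients are line bundles $G_1,\ldots,G_r$ with $\sum c_1(G_i)=c_1(E)$. Hence
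\[h^0(D\otimes E)\leq\sum_{i=1}^rh^0(D+G_i)=r\,h^0(D)+v'_D(c_1(E))+O(p^{n-2}).\]
For $k$ large, $E^\vee(k)$ is globally generated, so there is an exact sequence of vector bundles
\begin{equation}\label{e:EE}
0\to E\to\cO(k)^{\oplus N}\to E'\to0.
\end{equation}
It gives $h^0(D\otimes E)\geq Nh^0(D+kH)-h^0(D\otimes E')$. The upper bound for $E'$ now yields the lower bound for $E$.
\end{proof}

\begin{Remark}\label{R:hyp}
Assume (A)--(D), $n\geq2$, and that the triplet is big. Let $Y\not\subset\Sigma^\cup$ be any irreducible hypersurface of $X$, and let $V$ be its strict transform in a projective model. Then $h^0(M|V,D_p)=h^0(D_p)-h^0(D_p-V)$. By \eqref{e:dim} and Lemmas \ref{L:twist} and \ref{L:Lip},
\[\dim H^0_0(X|Y,L^p)=v'_\xi(V)\,p^{n-1}+O(p^{n-2}).\]
Thus \eqref{e:restr} holds for hypersurfaces contained in $A$ as well, with a coefficient that may vanish.
\end{Remark}

The next lemma shows that the multiplier ideal imposes few conditions on the sections of a fixed twist of $D$. For $k\geq0$, set
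\[\varepsilon_k(D)=h^0(D+kH)-h^0(\cF_D(k))\geq0.\]

\begin{Lemma}\label{L:eps}
For each fixed $k\geq0$ we have $\varepsilon_k(D)=O(p^{n-2})$.
\end{Lemma}

\begin{proof}
By \eqref{e:base}, $\varepsilon_0(D)=0$. Let $U_k=H^0(M,D+kH)$, and choose $s_1,s_2\in H^0(M,H)$ whose divisors have no common component. Then $s_1U_{k-1}\cap s_2U_{k-1}=s_1s_2U_{k-2}$. So the codimension of $s_1U_{k-1}+s_2U_{k-1}$ in $U_k$ equals
\[\dim U_k-2\dim U_{k-1}+\dim U_{k-2},\]
which is $O(p^{n-2})$ by Lemma \ref{L:twist}. Multiplication by $s_i$ maps $H^0(\cF_D(k-1))$ into $H^0(\cF_D(k))$. Therefore $\varepsilon_k(D)\leq2\varepsilon_{k-1}(D)+O(p^{n-2})$, and we conclude by induction.
\end{proof}

\subsection{Euler characteristics}

By \eqref{e:Nadel} and Kodaira's theorem,
\begin{equation}\label{e:van}
H^i(M,\cF_D(k))=H^i(M,\cO(k))=0\qquad\text{for }i>0,\ k\geq1.
\end{equation}
Recall that $\cS$ is \emph{$t$-regular} if $H^i(\cS(t-i))=0$ for all $i>0$. In that case $\cS(t)$ is globally generated, and for $j\geq0$ the sheaf $\cS$ is $(t+j)$-regular and the map $H^0(\cS(t))\otimes H^0(\cO(j))\to H^0(\cS(t+j))$ is onto. This is Mumford's theorem \cite[Theorem 1.8.5]{La04}, which holds in every characteristic.

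Set $b=n(n+1)$ and $c=b+1$. Call a vector bundle $E$ \emph{good} if $H^i(E(-j))=0$ for all $i>0$ and $0\leq j\leq b$. The construction in the next lemma is that of \cite[Section 3]{Ar04}.

\begin{Lemma}\label{L:res}
For every big line bundle $D$ there are exact sequences of coherent sheaves
\begin{equation}\label{e:res}
0\to\cS_j\to\cO(-j(n+1))^{\oplus r_j}\to\cS_{j-1}\to0,\qquad1\leq j\leq n,
\end{equation}
with $\cS_0=\cF_D$. Consequently, $H^i(\cF_D\otimes E)=0$ for all $i>0$ if $E$ is good.
\end{Lemma}

\begin{proof}
By \eqref{e:van}, $\cF_D$ is $(n+1)$-regular. It thus suffices to show that, if $\cS$ is $t$-regular, the kernel $\cS'$ of the surjection $H^0(\cS(t))\otimes\cO(-t)\to\cS$ is $(t+n+1)$-regular.

We have $H^1(\cS'(t+n))=0$, because $H^0(\cS(t))\otimes H^0(\cO(n))\to H^0(\cS(t+n))$ is onto and $H^1(\cO(n))=0$. For $2\leq i\leq n$ we have $H^i(\cS'(t+n+1-i))=0$, because $H^{i-1}(\cS(t+n+1-i))$ and $H^i(\cO(n+1-i))$ vanish. This proves the existence of \eqref{e:res}.

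If $E$ is good and $i>0$, tensoring \eqref{e:res} with $E$ gives
\[H^i(\cF_D\otimes E)\cong H^{i+1}(\cS_1\otimes E)\cong\cdots\cong H^{i+n}(\cS_n\otimes E)=0.\qedhere\]
\end{proof}

Let $K_0(M)$ be the Grothendieck ring of vector bundles on $M$. Coherent sheaves define classes in it through finite locally free resolutions.

\begin{Lemma}\label{L:chi}
For each fixed $\kappa\in K_0(M)\otimes\Q$,
\[\chi(\cF_D\cdot\kappa)=\rk(\kappa)\,h^0(D)+v'_D(c_1(\kappa))+O(p^{n-2}).\]
\end{Lemma}

\begin{proof}
The error
\[\lambda(\kappa)=\chi(\cF_D\cdot\kappa)-\rk(\kappa)\,h^0(D)-v'_D(c_1(\kappa))\]
is linear in $\kappa$. So it is enough to treat a vector bundle $E$.

If $E$ is good, then $\chi(\cF_D\otimes E)=h^0(\cF_D\otimes E)\leq h^0(D\otimes E)$ by Lemma \ref{L:res}. Lemma \ref{L:twist} gives the one-sided bound $\lambda(E)\leq C_Ep^{n-2}$.

For the other side, choose \eqref{e:EE} with $k>b$. Then $\cO(k)$ is good by \eqref{e:van}, and so is $E'$ by the cohomology sequence. By Lemmas \ref{L:twist} and \ref{L:eps},
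\[\lambda(\cO(k))=-\varepsilon_k(D)+O(p^{n-2})=O(p^{n-2}).\]
Since $\lambda(E)=N\lambda(\cO(k))-\lambda(E')$, the one-sided bound for $E'$ shows that $\lambda(E)=O(p^{n-2})$.

For arbitrary $E$, Serre's theorem gives $k_0$ such that $E(k)$ is good for all $k\geq k_0$. The function $k\mapsto\lambda(E(k))$ is a polynomial of degree at most $n$. Hence $\lambda(E)$ is a linear combination of $\lambda(E(k_0)),\ldots,\lambda(E(k_0+n))$, with coefficients depending only on $k_0$ and $n$.
\end{proof}

We apply this to the number
\[e(D)=\int_M\ch_n\big(\cF_D(c)\big).\]
The Chern character identifies $K_0(M)\otimes\Q$ with the rational Chow ring \cite[Example 15.2.16]{Fu98}. So there is a class $\kappa$, independent of $D$, with
\[\ch(\kappa)=\exp(cH)\,\Td(M)^{-1}=1+\big(cH+\tfrac12K\big)+\cdots.\]
The Hirzebruch-Riemann-Roch theorem gives $e(D)=\chi(\cF_D\cdot\kappa)$. By Lemma \ref{L:chi},
\begin{equation}\label{e:eh}
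e(D)=h^0(D)+v'_D\big(cH+\tfrac12K\big)+O(p^{n-2}).
\end{equation}

\subsection{Reduction to positive characteristic}

It remains to compare $e(D)$ with a volume. Write $\varepsilon(D)=\varepsilon_{c+n+1}(D)$.

\begin{Proposition}\label{P:Frob}
Every big line bundle $D$ on $M$ satisfies
\[e(D)\leq v(D+cH)\leq e(D)+\varepsilon(D).\]
\end{Proposition}

\begin{proof}
Fix $D$ and an integer $k\geq1$. Let $D_{(k)}=k(D+cH)-cH$, which is also big. We prove the analogous inequalities for $D$ and for $D_{(k)}$ on a common reduction of $M$, and then eliminate the volume of the reduction.

\smallskip
\emph{Step 1: the reduction.} Choose a finitely generated $\Z$-algebra $R\subset\C$ over which $M$, $H$ and $D$ are defined. We also require the following data to be defined over $R$, both for $D$ and for $D_{(k)}$: the ideal $\cJ=\cJ(\|D\|)$, the sequences \eqref{e:res}, and a finite locally free resolution of $\cF_D$. By generic flatness and the base change theorem, after localizing $R$ we may assume that:

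\begin{itemize}
\item the model of $M$ is smooth and projective over $R$, with geometrically connected fibers;
\item $H$ is very ample and $H-K$ is ample on the fibers;
\item all the sheaves above, and $\cO/\cJ$, are flat over $R$, so the exact sequences stay exact on the fibers;
\item the dimensions defining $\varepsilon(D)$ and $\varepsilon(D_{(k)})$ are the same on all fibers.
\end{itemize}

Take the fiber over a closed point of $\operatorname{Spec}R$, and extend scalars to an uncountable algebraically closed field. We get a smooth projective variety $\overline M$ of positive characteristic. We keep the same names for the sheaves induced on it; in particular, $\cJ$ denotes the reduction of the complex multiplier ideal. The line bundle $D+cH$ is big on $\overline M$, by semicontinuity. Hence the limit
\[\overline v=\lim_{j\to\infty}j^{-n}h^0\big(\overline M,j(D+cH)\big)\]
exists, by \cite[Theorem A]{LM09}, which is valid in any characteristic.

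Let $q$ be a power of the characteristic, and let $F:\overline M\to\overline M$ be the corresponding iterate of the absolute Frobenius map. It is finite and flat, so $E_q=F_\star\cO$ is a vector bundle of rank $q^n$. By the projection formula,
\[h^i(\cS\otimes E_q)=h^i(F^\star\cS)\]
for every coherent sheaf $\cS$. Duality for $F$ gives $E_q^\vee\cong F_\star\cO((1-q)K)$ (see \cite[Section 1.3]{BK05}). In Steps 2 and 3 we let $q\to\infty$, with $\overline M$ fixed.

\smallskip
\emph{Step 2: sections of $\cG\otimes E_q$, where $\cG=\cF_D(c)$.} For $0\leq j\leq b$ we have $c-j\geq1$ and $h^i(E_q(c-j))=h^i(\cO(q(c-j)H))$. By Serre's theorem, $E_q(c)$ is good for large $q$. The sequences \eqref{e:res} on $\overline M$ then show that $\cG\otimes E_q$ has no higher cohomology. So
\[h^0(\cG\otimes E_q)=\chi(\overline M,F^\star\cG).\]

By the splitting principle, $F^\star$ acts on $K_0(\overline M)$ as the Adams operation $\psi^q$. On a vector bundle, $\psi^q$ is given by a universal integral polynomial in the exterior powers. Euler characteristics are constant in flat families, so our locally free resolution yields $\chi(\overline M,\psi^q\cG)=\chi(M,\psi^q\cG)$. Since $\ch_j\circ\psi^q=q^j\ch_j$, the Riemann-Roch theorem on $M$ gives
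\begin{equation}\label{e:step2}
h^0(\cG\otimes E_q)=\sum_{j=0}^nq^j\int_M\ch_j(\cG)\Td_{n-j}(M)=q^ne(D)+O(q^{n-1}).
\end{equation}

\smallskip
\emph{Step 3: removing the ideal.} For $1\leq j\leq n$, the class $jH-K$ is ample and
\[E_q^\vee(j)\cong F_\star\cO\big(K+q(jH-K)\big).\]
So for large $q$ these bundles have no higher cohomology. Thus $E_q^\vee$ is $(n+1)$-regular, and $E_q^\vee(n+1)$ is globally generated.

Choose one closed point in the closure of each of the finitely many associated points of $\cO/\cJ$. A general $q^n$-tuple of sections of $E_q^\vee(n+1)$ is a basis of the fiber at each chosen point. It defines a morphism
\[\phi:E_q\to\cO(n+1)^{\oplus q^n}\]
which is an isomorphism at every associated point of $\cO/\cJ$. These are also the associated points of $E_q/\cJ E_q$. The kernel of $\phi\otimes\cO/\cJ$ is a subsheaf of $E_q/\cJ E_q$ which vanishes at all of them, so it is zero. In other words, a local section $\sigma$ of $E_q$ lies in $\cJ E_q$ if and only if all components of $\phi(\sigma)$ lie in $\cJ(n+1)$. Therefore $\phi$ induces an injection
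\[\frac{H^0\big(\cO(D+cH)\otimes E_q\big)}{H^0(\cG\otimes E_q)}\hookrightarrow\left(\frac{H^0\big(\cO(D+(c+n+1)H)\big)}{H^0\big(\cF_D(c+n+1)\big)}\right)^{\oplus q^n}.\]
It follows that
\[0\leq h^0\big(\overline M,q(D+cH)\big)-h^0(\cG\otimes E_q)\leq q^n\varepsilon(D).\]
Divide by $q^n$, use \eqref{e:step2} and let $q\to\infty$. We get
\begin{equation}\label{e:bar1}
e(D)\leq\overline v\leq e(D)+\varepsilon(D).
\end{equation}
The same argument applies to $D_{(k)}$ on $\overline M$. Since $D_{(k)}+cH=k(D+cH)$, it gives
\begin{equation}\label{e:bar2}
e(D_{(k)})\leq k^n\,\overline v\leq e(D_{(k)})+\varepsilon(D_{(k)}).
\end{equation}

\smallskip
\emph{Step 4: return to characteristic zero.} Eliminating $\overline v$ from \eqref{e:bar1} and \eqref{e:bar2}, we find
\begin{equation}\label{e:elim}
e(D)-k^{-n}\varepsilon(D_{(k)})\leq k^{-n}e(D_{(k)})\leq e(D)+\varepsilon(D).
\end{equation}
These inequalities involve only $M$, and they hold for every $k$. As $k\to\infty$, the class $D_{(k)}/k$ tends to the big class $D+cH$. So we may apply Lemma \ref{L:eps}, \eqref{e:eh} and \eqref{e:unif} (with $V=M$) to $D_{(k)}$, taking $p=k$. They give
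\[\varepsilon(D_{(k)})=O(k^{n-2}),\qquad e(D_{(k)})=v(D_{(k)})+O(k^{n-1}).\]
Hence $k^{-n}e(D_{(k)})\to v(D+cH)$, and the proposition follows from \eqref{e:elim}.
\end{proof}

\subsection{Proofs of Theorems \ref{T:global} and \ref{T:RR}}

\begin{proof}[Proof of Theorem \ref{T:RR}]
By Proposition \ref{P:Frob} and Lemmas \ref{L:eps} and \ref{L:Lip}(ii),
\[e(D)=v(D+cH)+O(p^{n-2})=v(D)+v'_D(cH)+O(p^{n-2}).\]
Comparing with \eqref{e:eh}, we obtain
\begin{equation}\label{e:RR}
h^0(D)=v(D)-\tfrac12\,v'_D(K)+O(p^{n-2}).
\end{equation}
This is the theorem for the trivial line bundle $E$. Lemma \ref{L:twist} gives the general case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:global}]
Projective models exist by Lemma \ref{L:model} with $Y=X$. On any of them $\xi$ is big and $\dim H^0_0(X,L^p)=h^0(D_p)$, as shown in Section \ref{SS:model}. By \eqref{e:Dp}, Lemma \ref{L:Lip}(ii) and homogeneity,
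\[v(D_p)=p^nv(\xi)-p^{n-1}v'_\xi(G_p)+O(p^{n-2}),\qquad v'_{D_p}(K)=p^{n-1}v'_\xi(K)+O(p^{n-2}).\]
Substituting these in \eqref{e:RR} gives the stated formula.
\end{proof}

\section{Examples}\label{S:Ex}

The first example shows that the remainders in Theorems \ref{T:restr} and \ref{T:global} are optimal in all dimensions.

\begin{Example}\label{E:F2}
Let $Z\to\PP^1$ be the Hirzebruch surface with a section $C$ of self-intersection $-2$. Let $f_0,f_1$ be two distinct fibers, and let $f$ be their class. For $1\leq m\leq n-1$, take
\[X=Z\times\PP^{n-2},\quad L=\cO(C+2f)\boxtimes\cO(1),\quad\Sigma_1=f_0\times\PP^{n-2},\quad\tau_1=1,\quad Y=f_1\times\PP^{m-1}.\]
We have $C+f=(\frac14C+f)+\frac34C$, and $\frac14C+f$ is ample. By \cite[Proposition 3.12]{CMN23}, $A\subset(C\times\PP^{n-2})\cup\Sigma_1$, so (E) holds.

The direct image of $\cO(p(C+f))$ on $\PP^1$ is $\bigoplus_{i=0}^p\cO(p-2i)$. Therefore
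\begin{align*}
\dim H^0_0(X,L^p)&=\Big\lfloor\frac{(p+2)^2}4\Big\rfloor\binom{p+n-2}{n-2},\\
\dim H^0_0(X|Y,L^p)&=\Big(\Big\lfloor\frac p2\Big\rfloor+1\Big)\binom{p+m-1}{m-1}.
\end{align*}
Each dimension is given by one polynomial for even $p$ and by another for odd $p$. The two polynomials differ in degree exactly $n-2$ in the first line, and exactly $m-1$ in the second. So neither expansion can be continued by a further term with constant coefficient.
\end{Example}

For $Y\subset A$, even the leading coefficient may fail to exist.

\begin{Example}\label{E:tors}
Let $\eta$ be a line bundle of order two on an elliptic curve, and let $P$ be one of degree one. On the ruled surface $Z=\PP(\eta\oplus P)$ we have
\[H^0(Z,\cO_Z(p))=\bigoplus_{i=0}^pH^0(\eta^{p-i}\otimes P^i),\]
so $\cO_Z(1)$ is big. Let $x$ lie on the section defined by the quotient $\eta\oplus P\to\eta$. The summands with $i>0$ vanish at $x$. Hence $x$ is a base point of $\cO_Z(p)$ exactly when $p$ is odd.

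Take $X=Z\times\PP^m$, $L=\cO_Z(1)\boxtimes\cO(2)$, $\Sigma_1=Z\times\PP^{m-1}$, $\tau_1=1$ and $Y=\{x\}\times\PP^m$. The triplet is big, $X$ is smooth and $Y\not\subset\Sigma_1$. Yet $\dim H^0_0(X|Y,L^p)$ equals $\binom{p+m}m$ for even $p$, and $0$ for odd $p$.
\end{Example}

Finally, we look at threefolds of the kind used in \cite{CS93}, and explain why their irrational behavior does not affect the second coefficient.

\begin{Example}\label{E:CS}
Let $P_0,P_1$ be line bundles on an abelian surface, with $P_0$ ample. Suppose that the segment $P_t=(1-t)P_0+tP_1$ leaves the ample cone at an irrational $t_0\in(0,1)$. Put $g(t)=P_t^2/2$, $M=\PP(P_0\oplus P_1)$ and $L=\cO_M(1)$.

On an abelian surface, a line bundle which is not nef has no sections, and an ample line bundle $P$ has $h^0(P)=P^2/2$. Hence
\[h^0(M,L^p)=\sum_{0\leq j\leq\lfloor pt_0\rfloor}p^2g(j/p),\]
which is a cubic polynomial in $p$ and $\lfloor pt_0\rfloor$. However, $g(t_0)=0$, so the Euler-Maclaurin formula gives
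\[h^0(M,L^p)=p^3\int_0^{t_0}g(t)\,dt+\frac{g(0)}2\,p^2+O(p).\]
The fractional part of $pt_0$ enters only at order $p=p^{n-2}$, in agreement with Theorem \ref{T:RR}.
\end{Example}

\end{document}
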